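\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\VV}{\mathrm{V}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\wKH}{\mathrm{wKH}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\res}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\bv}[1]{[\![#1]\!]}

\title[Weak Kurepa trees at successor cardinals]{The failure of the weak Kurepa hypothesis\\ at all successor cardinals}
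\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E05, 03E35, 03E55}
\keywords{Weak Kurepa trees, generalized Baire spaces, Mitchell forcing, Radin forcing}

\begin{document}

\begin{abstract}
A weak $\kappa$-Kurepa tree is a tree of height and cardinality $\kappa$ with more than $\kappa$ cofinal branches. Such trees correspond to closed subsets of the generalized Baire space ${}^\kappa\kappa$ that have density $\kappa$ and more than $\kappa$ points. Starting from a supercompact cardinal below a Mahlo cardinal, we construct a model of $\ZFC$ in which no successor cardinal carries a weak Kurepa tree. This is a global version of a theorem of Mitchell, and it strengthens the theorem of Foreman and Woodin that the $\GCH$ can fail everywhere.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kappa$ be an infinite regular cardinal. Its \emph{generalized Baire space} is the set ${}^\kappa\kappa$, where a basic open set consists of all functions extending a given element of ${}^{<\kappa}\kappa$. The closed subsets of this space are the sets
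$$[T]=\{x\in{}^\kappa\kappa\mid\forall\xi<\kappa\ \ x\res\xi\in T\},$$
where $T$ is a \emph{subtree} of ${}^{<\kappa}\kappa$, i.e.\ a subset closed under initial segments. Classical descriptive set theory starts from the fact that a countable tree can have uncountably many branches. In this paper, we show that the analogous statement can fail at all successor cardinals at once.

Recall that, for an uncountable regular cardinal $\kappa$, a \emph{weak $\kappa$-Kurepa tree} is a tree of height and cardinality $\kappa$ with more than $\kappa$ cofinal branches. It is a \emph{$\kappa$-Kurepa tree} if, in addition, its levels have cardinality less than $\kappa$. The \emph{weak Kurepa hypothesis} $\wKH(\kappa)$ states that a weak $\kappa$-Kurepa tree exists. Equivalently, some subtree $T$ of ${}^{<\kappa}\kappa$ satisfies $|T|\leq\kappa<|[T]|$. In topological terms, some subspace of ${}^\kappa\kappa$ has density at most $\kappa$ and cardinality greater than $\kappa$.

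Much of generalized descriptive set theory is concerned with such trees. The customary assumption $\kappa=\kappa^{<\kappa}$ makes ${}^{<\kappa}2$ a weak $\kappa$-Kurepa tree. Under this assumption, L\"ucke and Schlicht found a non-empty closed subset of ${}^\kappa\kappa$ that is not a continuous image of ${}^\kappa\kappa$ \cite[Theorem 1.5]{LS1}. In \cite{LS2}, they studied when the closed sets given by Kurepa trees are continuous images or retracts of ${}^\kappa\kappa$, and Lambie-Hanson and Stejskalov\'a continued this study in \cite{LHS}. This work leads to a more basic question: does $\ZFC$ prove that \emph{some} successor cardinal $\kappa$ carries a tree of size $\kappa$ with more than $\kappa$ branches of length $\kappa$?

Silver \cite{Si} showed that the L\'evy collapse $\Col(\kappa,{<}\theta)$ of an inaccessible cardinal $\theta$ removes all Kurepa trees at a successor cardinal $\kappa$. However, it also forces $\kappa=\kappa^{<\kappa}$, and hence $\wKH(\kappa)$. Mitchell \cite{Mi} introduced a forcing that removes all weak Kurepa trees at the successor of a given regular cardinal. Cox and Krueger \cite{CK} derived $\neg\wKH(\omega_1)$ from the existence of guessing models, and the guessing models of Mohammadpour and Veli\v ckovi\'c \cite{MV} handle $\omega_1$ and $\omega_2$ simultaneously. Honzik, Lambie-Hanson and Stejskalov\'a \cite{HLS} obtained $\neg\wKH(\aleph_{\omega+1})$. Honzik's survey \cite{Ho} discusses the problem of obtaining such compactness properties at many successive cardinals. We know of no earlier model in which the weak Kurepa hypothesis fails even at all successor cardinals below $\beth_\omega$.

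\subsection{Successor cardinals without weak Kurepa trees}

Our main result answers the above question in the negative, relative to large cardinals. Inaccessible cardinals are understood to be strongly inaccessible.

\begin{theorem}\label{thm:main}
Let $\kappa$ be a supercompact cardinal with a Mahlo cardinal above it. Then there is a generic extension in which $\kappa$ is inaccessible and $\VV_\kappa$ satisfies the following statements:
\begin{enumerate}
\item For every infinite cardinal $\nu$, there is no weak $\nu^+$-Kurepa tree.
\item For every uncountable regular cardinal $\gamma$, there is a weak $\gamma$-Kurepa tree if and only if $\gamma=\gamma^{<\gamma}$.
\item For every infinite cardinal $\nu$, the cardinal $\delta=2^\nu$ is weakly inaccessible and satisfies $\delta=\delta^{<\delta}$.
\end{enumerate}
\end{theorem}

Thus, in this model, a cardinal carries a weak Kurepa tree only when the complete binary tree is one. This still happens at a proper class of weakly inaccessible cardinals, and we do not know whether these exceptions can be removed. The theorem has the following consequence for generalized Baire spaces.

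\begin{corollary}\label{cor:spaces}
In the model $\VV_\kappa$ of Theorem \ref{thm:main}, the following statements are equivalent for every uncountable regular cardinal $\gamma$, and they hold for every successor cardinal $\gamma$:
\begin{enumerate}
\item Every subspace of ${}^\gamma\gamma$ of density at most $\gamma$ has at most $\gamma$ points.
\item Every non-empty closed subset of ${}^\gamma\gamma$ is a continuous image of ${}^\gamma\gamma$.
\item $\gamma^{<\gamma}>\gamma$.
\end{enumerate}
\end{corollary}

The next observation, which is essentially due to Baumgartner \cite{Ba}, shows that an extreme behaviour of the continuum function cannot be avoided in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:arith}
Let $\nu$ be an infinite cardinal. If $\wKH(\gamma)$ fails for all successor cardinals $\gamma$ with $\nu<\gamma\leq2^\nu$, then $2^\nu\geq\nu^{+\nu^+}$.
\end{proposition}

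In particular, statement (1) of Theorem \ref{thm:main} implies that the $\GCH$ fails everywhere. The consistency of this consequence is the theorem of Foreman and Woodin \cite{FW}, whose model also has weakly inaccessible powers. Statement (1) further implies that the Singular Cardinal Hypothesis fails at every singular strong limit cardinal. By \cite{Gi1}, its consistency therefore requires measurable cardinals of high Mitchell order.

\subsection{Intervals without weak Kurepa trees}

By Proposition \ref{prop:arith}, we have to treat very long intervals of cardinals below a single value of the continuum function. This is done by the following result.

\begin{theorem}\label{thm:block}
Let $\mu=\mu^{<\mu}$ be an infinite regular cardinal and let $\lambda>\mu$ be an inaccessible limit of inaccessible cardinals. Then there is a ${<}\mu$-directed closed partial order $\MM(\mu,\lambda)\subseteq\VV_\lambda$ that forces the following statements:
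\begin{enumerate}
\item $\lambda$ is weakly inaccessible and $2^\mu=\lambda=\lambda^{<\lambda}$.
\item $\wKH(\gamma)$ fails for every regular cardinal $\gamma$ with $\mu<\gamma<\lambda$.
\end{enumerate}
\end{theorem}

To combine such intervals, we use a preservation theorem. A partial order is \emph{$\alpha$-centered} if it is the union of $\alpha$ many subsets, in each of which any finitely many conditions have a common extension in the partial order.

\begin{theorem}\label{thm:pres}
Let $\alpha<\gamma$ be infinite cardinals with $\gamma$ regular. If $\wKH(\gamma)$ fails, then it fails in every generic extension by an $\alpha$-centered partial order.
\end{theorem}

This is a variant of a result of \cite{HLS}, where the ground model is assumed to satisfy a guessing model principle. The idea of applying such a result to Prikry-type forcing also comes from \cite{HLS}.

The proof of Theorem \ref{thm:main} follows the general plan of \cite{FW}. We prepare the cardinals just above a supercompact cardinal, and then use a version of Radin forcing \cite{Ra} that inserts the partial orders of Theorem \ref{thm:block} between successive points of the generic sequence. We prove all properties of this forcing that we need.

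\section{Counting branches}

This section contains the proofs of Theorem \ref{thm:pres} and Proposition \ref{prop:arith}.

\begin{proof}[Proof of Theorem \ref{thm:pres}]
Let $\PP$ be $\alpha$-centered. Then $\PP$ satisfies the $\alpha^+$-chain condition, so it preserves $\gamma$ and $\gamma^+$. Suppose that some condition forces $\wKH(\gamma)$. Since the cone below this condition is also $\alpha$-centered, we may assume that every condition does. Fix names $\dot t_\zeta$ for $\zeta<\gamma$ that are forced to enumerate a subtree of ${}^{<\gamma}\gamma$ without repetitions. Also fix names $\dot b_i$ for $i<\gamma^+$ that are forced to be pairwise distinct cofinal branches through this subtree.

By extending the centered subsets of $\PP$, we obtain ultrafilters $U_\eta$ for $\eta<\alpha$ on the Boolean completion of $\PP$ whose union contains every non-zero element. Given $\eta<\alpha$ and one of the above names $\dot s$, define $F_\eta(\dot s)\in{}^\gamma\gamma$ by
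$$F_\eta(\dot s)(\xi)=\begin{cases}\zeta+1&\text{if }\bv{\xi\leq\dom(\dot s)\wedge\dot s\res\xi=\dot t_\zeta}\in U_\eta,\\ 0&\text{if there is no such }\zeta<\gamma.\end{cases}$$
This is well-defined, because the enumeration has no repetitions. The set
$$S=\{F_\eta(\dot t_\zeta)\res\xi\mid\eta<\alpha,\ \zeta,\xi<\gamma\}$$
is a subtree of ${}^{<\gamma}\gamma$ of cardinality at most $\gamma$. Hence $|[S]|\leq\gamma$.

Fix $i<\gamma^+$. For every $\xi<\gamma$, there is $\eta<\alpha$ with $F_\eta(\dot b_i)(\xi)\neq0$. We can therefore choose $\eta_i<\alpha$ such that $f_i=F_{\eta_i}(\dot b_i)$ is non-zero on an unbounded set. If $f_i(\xi)=\zeta+1$, then $f_i\res\xi=F_{\eta_i}(\dot t_\zeta)\res\xi$, since $U_{\eta_i}$ is a filter. It follows that $f_i\in[S]$.

Now pick $i<k<\gamma^+$ with $\eta_i=\eta_k$ and $f_i=f_k$. By the chain condition, we have $\bv{\dot b_i\res\xi=\dot b_k\res\xi}=0$ for all sufficiently large $\xi<\gamma$. But this Boolean value belongs to $U_{\eta_i}$ whenever $f_i(\xi)\neq0$, a contradiction.
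\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arith}]
Suppose that $2^\nu<\nu^{+\nu^+}$, and let $\gamma$ be least with $2^\gamma>2^\nu$. Then $\nu<\gamma\leq2^\nu=2^{<\gamma}$. The cardinal $\gamma$ is regular, since otherwise $2^\gamma=(2^{<\gamma})^{\cof(\gamma)}=2^\nu$. Limit cardinals between $\nu$ and $\nu^{+\nu^+}$ have cofinality at most $\nu$. So $\gamma$ is a successor cardinal and $\wKH(\gamma)$ fails.

We show by induction on cardinals $\rho$ with $\gamma\leq\rho<\gamma^{+\gamma}$ that $|[T]|\leq\rho$ holds for every subtree $T$ of ${}^{<\gamma}\gamma$ with $|T|\leq\rho$. This is known for $\rho=\gamma$. If $\rho>\gamma$, then $\cof(\rho)\neq\gamma$. Write $T$ as an increasing union of $\cof(\rho)$ many subtrees of size less than $\rho$. Every element of $[T]$ is a branch through one of them, and so $|[T]|\leq\rho$. Applied to $T={}^{<\gamma}2$, this yields $2^\gamma\leq2^\nu$, a contradiction.
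\end{proof}

\section{Long Mitchell forcings}

In this section, we prove Theorem \ref{thm:block}. The partial order is a version of Mitchell's forcing \cite{Mi} in which one Cohen forcing serves a long sequence of collapses. Other combinations of many Mitchell collapses appear in work on the tree property, for example in \cite{CF}.

Call $\mu$ a \emph{base} if it is an infinite regular cardinal with $\mu=\mu^{<\mu}$. Call $\lambda$ \emph{suitable} if it is an inaccessible limit of inaccessible cardinals. Fix a base $\mu$ and a suitable $\lambda>\mu$.

Let $\Gamma$ consist of $\mu^+$, the inaccessible cardinals in $(\mu,\lambda)$, and the cardinals $\nu^+$ such that $\nu\in(\mu,\lambda)$ is a singular limit of inaccessible cardinals. For $\gamma\in\Gamma$, let $\gamma^*$ be the least inaccessible cardinal above $\gamma$. Then $\gamma^*$ is the next element of $\Gamma$, and every regular cardinal in $(\mu,\lambda)$ belongs to one of the intervals $[\gamma,\gamma^*)$.

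We write $\Add(\mu,X)$ for the partial functions from $X\times\mu$ to $2$ of size less than $\mu$, and $\Col(\gamma,\eta)$ for the partial functions from $\gamma$ to $\eta$ of size less than $\gamma$. Both are ordered by reverse inclusion. Our partial orders need not be antisymmetric.

\begin{definition}
Let $\TT$ be the set of all functions $p$ with the following properties:
\begin{enumerate}
\item $\dom(p)$ is a bounded subset of $\lambda$ contained in $\bigcup_{\gamma\in\Gamma}[\gamma,\gamma^*)$, and $|\dom(p)\cap\gamma^*|<\gamma$ for all $\gamma\in\Gamma$.
\item If $\gamma\in\Gamma$ and $\eta\in\dom(p)\cap[\gamma,\gamma^*)$, then $p(\eta)$ is a nice $\Add(\mu,\eta+1)$-name for a subset of $\gamma\times\eta$ that is forced to be a condition in $\Col(\gamma,\eta)$.
\end{enumerate}
If $A$ is $\Add(\mu,\lambda)$-generic and $p\in\TT$, then $p^A$ denotes the function $\eta\mapsto p(\eta)^A$ on $\dom(p)$. We write $p^A\leq q^A$ if $\dom(p)\supseteq\dom(q)$ and $p^A(\eta)\supseteq q^A(\eta)$ for all $\eta\in\dom(q)$. The partial order $\MM(\mu,\lambda)$ consists of the pairs $(a,p)\in\Add(\mu,\lambda)\times\TT$, with
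$$(a,p)\leq(b,q)\ \Longleftrightarrow\ a\supseteq b\ \wedge\ a\Vdash p^{\dot A}\leq q^{\dot A}.$$
\end{definition}

\begin{proposition}\label{prop:coherence}
\begin{enumerate}
\item $\MM(\mu,\lambda)$ is a ${<}\mu$-directed closed subset of $\VV_\lambda$.
\item If $\beta\in(\mu,\lambda)$ is suitable, then $\MM(\mu,\beta)$ is the suborder $\MM(\mu,\lambda)\cap\VV_\beta$. This suborder contains every condition that is weaker than one of its elements.
\end{enumerate}
\end{proposition}

\begin{proof}
Given a directed set of fewer than $\mu$ conditions $(a_i,p_i)$, let $a=\bigcup_ia_i$ and $\dom(p)=\bigcup_i\dom(p_i)$. Let $p(\eta)$ name the union of the $p_i(\eta)$ if this union is a condition, and $\emptyset$ otherwise. Then $(a,p)$ is a lower bound. The other statements hold because conditions are bounded, the definition at a coordinate $\eta$ does not depend on $\lambda$, and domains only grow under extension.
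\end{proof}

Let $A$ be $\Add(\mu,\lambda)$-generic over $\VV$. For an interval $X\subseteq\lambda$, set
$$\TT_X=\{p\in\TT\mid\dom(p)\subseteq X\},\qquad\QQ_X=\{p^A\mid p\in\TT_X\}.$$
Then $\MM(\mu,\lambda)$ is dense in $\Add(\mu,\lambda)*\dot\QQ_\lambda$. For $\zeta<\lambda$, we have $\QQ_\lambda\cong\QQ_\zeta\times\QQ_{[\zeta,\lambda)}$ and $\QQ_\zeta\in\VV[A\res\zeta]$. Let $g$ be $\QQ_\lambda$-generic over $\VV[A]$, and write $g\res X=g\cap\QQ_X$.

For $\xi\leq\min(X)+1$, let $\TT^\xi_X\in\VV[A\res\xi]$ be the set $\TT_X$ with the ordering
$$p\leq_\xi q\ \Longleftrightarrow\ \exists a\in A\res\xi\ \ (a,p)\leq(a,q).$$

\begin{lemma}\label{lem:terms}
\begin{enumerate}
\item The map $p\mapsto p^A$ is a projection from $\TT^\xi_X$ to $\QQ_X$.
\item If $\gamma\in\Gamma$ and $X\subseteq[\gamma,\lambda)$, then $\TT^\xi_X$ is ${<}\gamma$-closed in $\VV[A\res\xi]$.
\end{enumerate}
\end{lemma}

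\begin{proof}
(1) The map is surjective and preserves the order. Suppose that $q^A\leq p^A$ and that $a\in A$ forces this. Define $r\in\TT_X$ on $\dom(q)$ by letting $r(\eta)$ name $q(\eta)$ if the restriction of $a$ to $(\eta+1)\times\mu$ lies in $\dot A$, and $p(\eta)$ otherwise. Here, we read $p(\eta)$ as $\emptyset$ if $\eta\notin\dom(p)$. Then $r\leq_0p$ and $r^A=q^A$.

(2) Suppose that $\rho<\gamma$ and that $a\in A\res\xi$ forces $\langle\dot p_i\mid i<\rho\rangle$ to be decreasing. By the $\mu^+$-chain condition, there is a set in $\VV$ of fewer than $\gamma$ elements of $\TT_X$ that contains all possible values of the $\dot p_i$ below $a$. The union $d$ of their domains satisfies the first requirement in the definition of $\TT$. For $\eta\in d$, let $p(\eta)$ name the union of the evaluations of the $\dot p_i(\eta)$ if this union is a condition, and $\emptyset$ otherwise. Since $\xi\leq\eta+1$, this can be done with an $\Add(\mu,\eta+1)$-name. The condition $a$ forces that the first alternative occurs at every $\eta\in d$. If $a'\in A\res\xi$ extends $a$ and forces $\dot p_i=\check q$, then $(a',p)\leq(a',q)$. Hence $p$ is a lower bound.
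\end{proof}

By (1), every $\QQ_X$-generic extension of a model containing the projection is contained in a $\TT^\xi_X$-generic extension of that model. We combine this with \emph{Easton's Lemma}: if $\theta$ is regular, $\PP$ satisfies the $\theta$-chain condition and $\PP'$ is ${<}\theta$-closed, then $\PP'$ adds no sequences of ordinals of length less than $\theta$ to a $\PP$-generic extension.

\begin{lemma}\label{lem:factor}
Let $\theta=\mu^+$, or let $\theta=\gamma^*$ for some $\gamma\in\Gamma$. Then $\Add(\mu,\lambda)*\dot\QQ_\theta$ satisfies the $\theta$-chain condition, and every sequence of ordinals of length less than $\theta$ in $\VV[A,g]$ belongs to $\VV[A,g\res\theta]$.
\end{lemma}

\begin{proof}
If $\theta=\mu^+$, then $\QQ_\theta$ is trivial and the chain condition is standard. Let $\theta=\gamma^*$ and consider $\theta$ many conditions $(a,p)$ with $p\in\TT_\theta$. The domains of $a$ and $p$ have size less than $\gamma$, and $\theta$ is inaccessible. We may therefore assume that these domains form $\Delta$-systems. There are fewer than $\theta$ possible restrictions to the roots, and two conditions with the same restrictions are compatible.

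The second statement follows from Lemma \ref{lem:terms} and Easton's Lemma, applied to $\TT^0_{[\theta,\lambda)}$.
\end{proof}

We also need two known results on adding branches. The first goes back to Mitchell, and we recall the argument (see \cite{Un}).

\begin{lemma}\label{lem:fresh}
Let $\mu$ be a base and let $\gamma$ be an ordinal with $\cof(\gamma)>\mu$. Let $\PP$ be of one of the following forms:
\begin{enumerate}
\item $\Add(\mu,X)$.
\item $\Add(\mu,1)*\dot{\mathbb S}$, where $\dot{\mathbb S}$ is forced to be ${<}\mu^+$-closed.
\end{enumerate}
Then $\PP$ adds no new function from $\gamma$ to $\gamma$ all of whose proper initial segments lie in the ground model.
\end{lemma}

\begin{proof}
(1) Suppose that $p$ forces $\dot b$ to be such a function. By recursion on $i<\mu^+$, choose $\xi_i<\gamma$ and $p^0_i,p^1_i\leq p$ that decide $\dot b\res\sup_{k<i}\xi_k$ in the same way and decide $\dot b\res\xi_i$ in different ways. The pairs $(p^0_i,p^1_i)$ form an antichain in $\PP\times\PP$. This is impossible, because $\PP\times\PP$ satisfies the $\mu^+$-chain condition.

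(2) By \cite[Lemma 13]{Ha}, extensions by $\PP$ have the $\mu^+$-approximation property. This means that a subset $b$ of the ground model belongs to it, provided that $b\cap x$ does for every ground model set $x$ of size at most $\mu$. Since $\cof(\gamma)>\mu$, this applies to the functions in question.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
First, suppose that some $\delta\in\Gamma\cup\{\lambda\}$ has cofinality $\tau<\delta$ in $\VV[A,g]$. Let $\theta=\mu^+$ if $\tau\leq\mu$, and let $\theta=\gamma^*$ if $\tau\in[\gamma,\gamma^*)$ with $\gamma\in\Gamma$. Then $\tau<\theta\leq\delta$. By Lemma \ref{lem:factor}, $\delta$ is singular in an extension with the $\theta$-chain condition, which is impossible.

For $\gamma\in\Gamma$, every $\eta\in[\gamma,\gamma^*)$ is collapsed to $\gamma$. Hence, in $\VV[A,g]$, the set $\Gamma$ consists of the regular cardinals in $(\mu,\lambda)$, we have $\gamma^+=\gamma^*$ for all $\gamma\in\Gamma$, and $\lambda$ is weakly inaccessible. Counting nice names with the help of Lemma \ref{lem:factor} shows that $\lambda$ has only $\lambda$ bounded subsets in $\VV[A,g]$. Since $A$ adds $\lambda$ subsets of $\mu$, statement (1) follows.

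For (2), fix $\gamma\in\Gamma$ and set $\theta=\gamma^*$. For $\zeta\leq\theta$, let $N_\zeta=\VV[A\res\zeta,g\res\zeta]$.

\begin{claim*}
If $\gamma\leq\zeta<\theta$ and all proper initial segments of $b\in({}^\gamma\gamma)^{N_\theta}$ lie in $N_\zeta$, then $b\in N_\zeta$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $N=\VV[A\res(\zeta+1),g\res\zeta]$, let $A'=A\res(\zeta,\theta)$ and let $\mathbb S=\TT^{\zeta+1}_{[\zeta,\theta)}$. Then $N$ is an $\Add(\mu,1)$-generic extension of $N_\zeta$, the filter $A'$ is generic over $N$, and $N_\theta$ is a $\QQ_{[\zeta,\theta)}$-generic extension of $N[A']$.

Lemma \ref{lem:terms} and Easton's Lemma, applied to $\Add(\mu,\zeta+1)$ and $\TT^0_\zeta$, show that $N$ and $\VV[A\res(\zeta+1)]$ have the same $\mu$-sequences of ordinals. By Lemma \ref{lem:terms}(2), $\mathbb S$ is therefore ${<}\mu^+$-closed in $N$. By Lemma \ref{lem:terms}(1), a further extension contains an $\mathbb S$-generic filter $H$ over $N[A']$ with
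$$N_\theta\subseteq N[A'][H]=N[H][A'].$$
In $N[H]$, the cardinal $\mu$ is a base and $\cof(\gamma)>\mu$. Now Lemma \ref{lem:fresh}(1) gives $b\in N[H]$, and Lemma \ref{lem:fresh}(2) gives $b\in N_\zeta$.
\end{proof}

Let $S$ be a subtree of ${}^{<\gamma}\gamma$ of size at most $\gamma$ in $N_\theta$. It is coded by a subset of $\gamma$, so the $\theta$-chain condition yields $\zeta\in[\gamma,\theta)$ with $S\in N_\zeta$. As $N_\zeta$ is obtained by a forcing of size less than $\theta$, the cardinal $\theta$ is inaccessible there. By the claim, $S$ has fewer than $\theta=\gamma^+$ cofinal branches in $N_\theta$. Thus $\wKH(\gamma)$ fails in $N_\theta$.

Next, suppose that $\wKH(\gamma)$ holds in $\VV[A,g\res\theta]=N_\theta[A\res[\theta,\lambda)]$. By the $\mu^+$-chain condition, a witnessing tree and $\theta$ of its branches lie in $N_\theta[A\res J]$ for some set $J\subseteq[\theta,\lambda)$ of size $\theta$ in $N_\theta$. In $N_\theta$, we have $\mu=\mu^{<\mu}$ and $|J|\leq2^\mu$. Under these assumptions, the theorem of Engelking and Kar\l owicz \cite{EK} provides $\mu$ many functions from $J\times\mu$ to $2$ such that every condition in $\Add(\mu,J)$ is contained in one of them. Hence $\Add(\mu,J)$ is $\mu$-centered in $N_\theta$, contradicting Theorem \ref{thm:pres}.

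So $\wKH(\gamma)$ fails in $\VV[A,g\res\theta]$. By Lemma \ref{lem:factor}, this model contains all subsets of $\gamma$ in $\VV[A,g]$. Therefore $\wKH(\gamma)$ also fails in $\VV[A,g]$.
\end{proof}

\section{Measure sequences}

We now construct the measures for the Radin forcing. For an infinite cardinal $\alpha$, we write $\alpha'=2^\alpha$ and $\alpha''=2^{\alpha'}$.

\begin{definition}
A suitable cardinal $\alpha$ is \emph{prepared} if $\alpha'$ and $\alpha''$ are weakly inaccessible bases and $\wKH(\gamma)$ fails for all regular $\gamma\in(\alpha,\alpha'')\setminus\{\alpha'\}$.
\end{definition}

\begin{lemma}\label{lem:prep}
If $\kappa$ is supercompact and there is a Mahlo cardinal above $\kappa$, then $\kappa$ is supercompact and prepared in a generic extension.
\end{lemma}

\begin{proof}
By Laver's theorem \cite{La}, a forcing of size $\kappa$ makes the supercompactness of $\kappa$ indestructible under ${<}\kappa$-directed closed forcing. In this extension, choose suitable cardinals $\lambda_1,\lambda_2$ with $\kappa<\lambda_1<\lambda_2$. Force with $\MM(\lambda_1,\lambda_2)$, which leaves $\lambda_1$ suitable, and then with $\MM(\kappa,\lambda_1)$. The cardinal $\kappa$ remains supercompact.

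The second forcing has size $\lambda_1$ and is therefore $\lambda_1$-centered. By Theorem \ref{thm:pres}, it preserves both conclusions of Theorem \ref{thm:block} for the first forcing. Another application of Theorem \ref{thm:block} shows that $\kappa$ is prepared, with $\kappa'=\lambda_1$ and $\kappa''=\lambda_2$.
\end{proof}

Our measures concentrate on pairs consisting of a smaller measure sequence and a condition for the forcing to be inserted above it. Letting measure sequences carry information about the inserted forcing is an idea of \cite{FW}. Property (c) below replaces the guiding generic filters used in \cite{Cu}.

\begin{definition}\label{def:ms}
We define the \emph{measure sequences on $\alpha$} by recursion on prepared cardinals $\alpha$. If $v$ is a measure sequence on $\beta$, then we write $\kappa_v=\beta$. Let $X_\alpha$ be the set of pairs $(v,r)$ such that $v$ is a measure sequence with $\kappa_v<\alpha$ and $r\in\MM(\kappa_v'',\alpha)$.

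A measure sequence on $\alpha$ is a pair $w=(\alpha,\langle U_\xi\mid\xi<\tau\rangle)$ such that $\tau<(2^\alpha)^+$ and each $U_\xi$ is an ultrafilter on $X_\alpha$ with the following properties:
\begin{enumerate}
\item[(a)] For every $x\in\VV_\alpha$, we have $\{(v,r)\mid x\in\VV_{\kappa_v}\}\in U_\xi$. Moreover, if $A_x\in U_\xi$ for all $x\in\VV_\alpha$, then
$$\{(v,r)\mid\forall x\in\VV_{\kappa_v}\ (v,r)\in A_x\}\in U_\xi.$$
\item[(b)] For every $A\subseteq X_\alpha$, we have
$$\{(v,r)\mid A\cap\VV_{\kappa_v}\in F_v\}\in U_\xi\ \Longleftrightarrow\ \forall\zeta<\xi\ \ A\in U_\zeta.$$
\item[(c)] If $D_v$ is dense open in $\MM(\kappa_v'',\alpha)$ for every $v$ with $\kappa_v<\alpha$, then $\{(v,r)\mid r\in D_v\}\in U_\xi$.
\end{enumerate}
We call the $U_\xi$ the \emph{measures of $w$}. We let $F_w$ be the set of subsets of $X_\alpha$ that belong to all measures of $w$.
\end{definition}

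We allow $\tau=0$, in which case $F_w$ contains all subsets of $X_\alpha$, including $\emptyset$. By Proposition \ref{prop:coherence}, we have $X_\alpha\subseteq\VV_\alpha$, and $X_\alpha\cap\VV_\beta=X_\beta$ for prepared $\beta<\alpha$. Property (a) implies that $F_w$ is closed under intersections of fewer than $\alpha$ sets.

\begin{lemma}\label{lem:exist}
Let $\kappa$ be supercompact and prepared. Let $j:\VV\to M$ be an elementary embedding with critical point $\kappa$ such that $j(\kappa)>\kappa''$ and ${}^{\kappa''}M\subseteq M$. Then there is a measure sequence $u$ on $\kappa$ with at least one measure and a condition $q\in\MM(\kappa'',j(\kappa))^M$ such that $(u,q)\in j(A)$ for all $A\in F_u$.
\end{lemma}

\begin{proof}
By the closure of $M$, the cardinal $\kappa$ is prepared in $M$ with the same value of $\kappa''$. Moreover, $\VV$ and $M$ have the same measure sequences on cardinals up to $\kappa$.

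We define $U_\xi$ and $q_\xi$ by recursion on $\xi<(2^\kappa)^+$. Suppose that $u_\xi=(\kappa,\langle U_\zeta\mid\zeta<\xi\rangle)$ is a measure sequence. There are at most $2^\kappa$ families $D=\langle D_v\mid\kappa_v<\kappa\rangle$ as in (c). For each of them, $j(D)_{u_\xi}$ is dense open in $\MM(\kappa'',j(\kappa))^M$. The collection of these dense sets belongs to $M$, the partial order is ${<}\kappa''$-closed, and $2^\kappa<\kappa''$. We can therefore choose $q_\xi$ in their intersection. Set
$$U_\xi=\{A\subseteq X_\kappa\mid(u_\xi,q_\xi)\in j(A)\}.$$
Then (a) holds because $j$ fixes the elements of $\VV_\kappa$. Property (b) holds because $j(A)\cap\VV_\kappa=A$, and (c) holds by the choice of $q_\xi$.

The sets $F_{u_\xi}$ form a decreasing sequence of length $(2^\kappa)^+$, and each has size at most $2^\kappa$. Hence there is $\tau>0$ with $F_{u_\tau}=F_{u_{\tau+1}}$, that is, $F_{u_\tau}\subseteq U_\tau$. Then $u=u_\tau$ and $q=q_\tau$ are as required.
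\end{proof}

The ordinal $\tau$ in this proof is a weak repeat point in the usual sense of Radin forcing (see \cite{Gi2}).

\section{Radin forcing with interleaved Mitchell forcings}

Throughout this section, $\mu$ is a base and $w$ is a measure sequence with $\mu<\kappa_w$.

\begin{definition}
The conditions of $\RR(\mu,w)$ are the finite sequences
$$p=\langle r_1,(w_1,B_1),r_2,(w_2,B_2),\dots,r_n,(w_n,B_n)\rangle$$
with $n\geq1$ and the following properties:
\begin{enumerate}
\item The $w_i$ are measure sequences with $\mu<\kappa_{w_1}<\dots<\kappa_{w_n}$ and $w_n=w$. Moreover, $B_i\in F_{w_i}$.
\item $r_1\in\MM(\mu,\kappa_{w_1})$, and $r_{i+1}\in\MM(\kappa''_{w_i},\kappa_{w_{i+1}})$ for $1\leq i<n$.
\end{enumerate}
We call the $w_i$ the \emph{points} of $p$. We say that $B_i$ and, if $i<n$, also $r_{i+1}$ are \emph{attached} to $w_i$. A condition $q$ extends $p$ if the following statements hold:
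\begin{enumerate}
\item[(i)] The first entry of $q$ extends $r_1$.
\item[(ii)] Every $w_i$ is a point of $q$. The set attached to it in $q$ is contained in $B_i$ and, if $i<n$, the condition attached to it in $q$ extends $r_{i+1}$.
\item[(iii)] Let $v$ be a point of $q$ but not of $p$, with attached set $B$ and attached condition $r'$. If $i$ is least with $\kappa_v<\kappa_{w_i}$, then $B\subseteq B_i$ and there is $r\geq r'$ with $(v,r)\in B_i$. We call $(v,r)$ a \emph{witness} for $v$.
\end{enumerate}
\end{definition}

Here, Mitchell conditions with the same base are compared by means of Proposition \ref{prop:coherence}(2). The ordering is transitive, because (iii) requires $B\subseteq B_i$.

A condition is \emph{simple} if $n=1$. A \emph{lower part} is a sequence obtained by deleting the last entry of a condition. Lower parts belong to $\VV_{\kappa_w}$, and finitely many conditions with the same lower part have a common extension. This gives the first of the following statements. The other two are immediate from the definition.

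\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item $\RR(\mu,w)$ is $\kappa_w$-centered and has size at most $2^{\kappa_w}$.
\item Let $p=p_0\cat p_1$ be a condition such that $p_0$ ends with a pair $(v,B)$ with $v\neq w$. Then concatenation is an isomorphism between the product of the cones below $p_0$ in $\RR(\mu,v)$ and below $p_1$ in $\RR(\kappa_v'',w)$, and the cone below $p$.
\item If $w$ has no measures, then the cone below $\langle r,(w,\emptyset)\rangle$ consists of simple conditions and is isomorphic to the cone below $r$ in $\MM(\mu,\kappa_w)$.\qed
\end{enumerate}
\end{proposition}

The proof of the next lemma adapts the proof of the Prikry property for Radin forcing given in \cite{Gi2}.

\begin{lemma}\label{lem:prikry}
For every sentence $\sigma$ of the forcing language, every simple condition has a simple extension that decides $\sigma$.
\end{lemma}

\begin{proof}
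Let $\langle r,(w,A)\rangle$ be given, with $w=(\alpha,\langle U_\xi\mid\xi<\tau\rangle)$. By Proposition \ref{prop:basic}(3), we may assume that $\tau>0$. Set $\sigma_0=\sigma$ and $\sigma_1=\neg\sigma$. For a lower part $d$ and $i<2$, let $Y_{d,i}$ be the set of all $(v,s)\in X_\alpha$ such that some condition of the form
$$d\cat\langle(v,B),s,(w,C)\rangle$$
forces $\sigma_i$. These sets are closed under strengthening $s$. Let $Y_d=Y_{d,0}\cup Y_{d,1}$. For every $v$, the set
$$D_{d,v}=\{s\in\MM(\kappa_v'',\alpha)\mid(v,s)\in Y_d\ \vee\ \forall s'\leq s\ (v,s')\notin Y_d\}$$
is dense open. By Definition \ref{def:ms}(c), the measure $U_\xi$ contains
$$A_{d,\xi}=\{(v,s)\mid s\in D_{d,v}\ \wedge\ \forall i<2\ [(v,s)\in Y_{d,i}\leftrightarrow Y_{d,i}\in U_\xi]\}.$$
Let $A^*$ consist of all $(v,s)\in A$ for which there is $\xi<\tau$ such that $(v,s)\in A_{d,\xi}$ for all lower parts $d\in\VV_{\kappa_v}$. By (a), we have $A^*\in F_w$. Set $p^*=\langle r,(w,A^*)\rangle$.

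Take an extension of $p^*$ of minimal length that decides $\sigma$, and suppose that it is not simple. Write it as $d\cat\langle(v,B'),s',(w,C')\rangle$, and let $(v,s)\in A^*$ be a witness for $v$. Since $d\in\VV_{\kappa_v}$, there is $\xi<\tau$ with $(v,s)\in A_{d,\xi}$. We have $s'\leq s$ and $(v,s')\in Y_d$, so $s\in D_{d,v}$ implies $(v,s)\in Y_{d,i}$ for some $i<2$. Hence $Y=Y_{d,i}$ belongs to $U_\xi$.

For each $x=(v,s)\in Y$, fix a condition
$$q_x=d\cat\langle(v,B_x),s,(w,C_x)\rangle$$
that forces $\sigma_i$. Let $B$ be the set of all $y$ with $\{x\in Y\mid y\in B_x\}\in U_\xi$, and define
\begin{align*}
A^0&=\{(v,s)\in B\mid B\cap\VV_{\kappa_v}\in F_v\},\\
A^1&=\{(v,s)\in Y\mid B_{(v,s)}=B\cap\VV_{\kappa_v}\},\\
A^2&=\{(v,s)\in X_\alpha\mid A^1\cap\VV_{\kappa_v}\text{ belongs to some measure of }v\},\\
C&=\{(v,s)\in X_\alpha\mid\forall x\in Y\cap\VV_{\kappa_v}\ (v,s)\in C_x\}.
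\end{align*}
Property (a) yields $C\in F_w$. Applied to the sets $\{x\in Y\mid y\in B_x\leftrightarrow y\in B\}$ for $y\in\VV_\alpha$, it also yields $A^1\in U_\xi$. By (b), it follows that $B\in U_\zeta$ for all $\zeta<\xi$, and then that $A^0\in U_\zeta$ for all $\zeta<\xi$. Applying (b) to $X_\alpha\setminus A^1$ shows that $A^2\in U_\zeta$ whenever $\xi<\zeta<\tau$. Therefore
$$C^*=A^*\cap C\cap(A^0\cup A^1\cup A^2)\in F_w,$$
and $q^*=d\cat\langle(w,C^*)\rangle$ is an extension of $p^*$.

\begin{claim*}
Every extension of $q^*$ is compatible with $q_x$ for some $x\in A^1$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Write the given extension as
$$e=d'\cat\langle(v_1,E_1),s_1',\dots,(v_m,E_m),s_m',(v_{m+1},E_{m+1})\rangle,$$
where $v_1,\dots,v_{m+1}=w$ are the points of $e$ above all points of $d$. Every $E_k$ is contained in $C^*$. For $k\leq m$, fix a witness $x_k=(v_k,s_k)\in C^*$ for $v_k$. Since $s_k\geq s'_k$, Proposition \ref{prop:coherence}(2) shows that $x_k\in\VV_{\kappa_{v_{k+1}}}$. Let $l\leq m$ be least with $x_l\notin A^0$, and let $l=m+1$ if there is no such index.

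We first arrange that $l\leq m$ and $x_l\in A^1$. If this fails, then $l=m+1$ or $x_l\in A^2$. In both cases, some measure $U$ of $v_l$ contains $A^1\cap\VV_{\kappa_{v_l}}$. By (a) and (b) for $U$, there is $(v,s)\in A^1\cap E_l$ such that $\mu<\kappa_v$, $E_l\cap\VV_{\kappa_v}\in F_v$, and the part of $e$ preceding $(v_l,E_l)$ belongs to $\VV_{\kappa_v}$. Insert the entries $(v,E_l\cap\VV_{\kappa_v})$ and $s$ directly before $(v_l,E_l)$, and use $(v,s)$ as the witness for $v$. This gives an extension of $e$ of the desired form.

Now set $x=x_l$. Define $e^*$ from $e$ by replacing $E_k$ with
$$E_k^*=\begin{cases}E_k\cap B&\text{if }k\leq l,\\ \{(v,s)\in E_k\mid x\in\VV_{\kappa_v}\}&\text{if }k>l.\end{cases}$$
We have $E_k^*\in F_{v_k}$. For $k<l$, this holds because $x_k\in A^0$. For $k=l$, it holds because $x\in A^1$, and for $k>l$ it follows from (a). Thus $e^*$ is a condition below $e$.

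Since $B_x=B\cap\VV_{\kappa_{v_l}}$, we have $x_k\in B_x$ for $k<l$ and $E^*_k\subseteq B_x$ for $k\leq l$. Since $C^*\subseteq C$, we have $x_k\in C_x$ for $l<k\leq m$ and $E_k^*\subseteq C_x$ for $l<k\leq m+1$. Together with $s'_l\leq s_l$ and $e\leq q^*$, this shows that $e^*\leq q_x$.
\end{proof}

By the claim, $q^*$ forces $\sigma_i$. But $q^*$ is shorter than the chosen extension of $p^*$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:bounded}
Forcing with $\RR(\mu,w)$ adds no bounded subsets of $\mu$.
\end{lemma}

\begin{proof}
Decreasing sequences of fewer than $\mu$ simple conditions have simple lower bounds. By Lemma \ref{lem:prikry}, every simple condition therefore has a simple extension that decides any given collection of fewer than $\mu$ sentences.

We now argue by induction on $\kappa_w$. Let $p$ force that $\dot x$ is a subset of some $\rho<\mu$. If $p$ is simple, then the above remark gives an extension of $p$ that decides $\dot x$. Otherwise, let $v$ be the last point of $p$ below $w$, and write $p=p_0\cat p_1$ as in Proposition \ref{prop:basic}(2). Then $p_1$ is a simple condition in $\RR(\kappa_v'',w)$.

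Force with the second factor first, and regard $\dot x$ as an $\RR(\mu,v)$-name in the resulting extension. There are at most $2^{\kappa_v}<\kappa_v''$ sentences of the form ``$s\Vdash\xi\in\dot x$'' with $s\leq p_0$ and $\xi<\rho$. By the above remark for the base $\kappa''_v$, some $p_1^*\leq p_1$ decides all of them. Then $p_0\cat p_1^*$ forces that $\dot x$ belongs to the $\RR(\mu,v)$-generic extension of $\VV$. By the induction hypothesis, it forces $\dot x\in\VV$.
\end{proof}

The last lemma of this section is the usual argument with a weak repeat point.

\begin{lemma}\label{lem:regular}
If $\kappa$, $j$, $u$ and $q$ are as in Lemma \ref{lem:exist}, then $\RR(\omega,u)$ preserves the regularity of $\kappa$.
\end{lemma}

\begin{proof}
Suppose that $\delta<\kappa$ and that $p$ forces $\dot f$ to be a function from $\delta$ to $\kappa$. For $i<\delta$, choose a maximal antichain $\mathcal A_i$ below $p$ of conditions that decide $\dot f(i)$. By Proposition \ref{prop:basic}(1), the set $\mathcal A=\{p\}\cup\bigcup_{i<\delta}\mathcal A_i$ has size at most $\kappa$. If $s=d\cat\langle(u,C_s)\rangle\in\mathcal A$, then $j(s)=d\cat\langle(j(u),j(C_s))\rangle$. The set $B=\bigcap_{s\in\mathcal A}j(C_s)$ belongs to $F_{j(u)}$ in $M$. Let $p_1=\langle q,(j(u),B)\rangle$.

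If $s\in\mathcal A$ and $s'\leq s$ in $\RR(\omega,u)$, then $s'\cat p_1\leq j(s)$ in $j(\RR(\omega,u))$. This follows from $C_s\subseteq j(C_s)$, $(u,q)\in j(C_s)$ and $B\subseteq j(C_s)$. In particular, $p\cat p_1\leq j(p)$.

Fix $i<\delta$. By Proposition \ref{prop:basic}(2) and the maximality of $\mathcal A_i$, every extension of $p\cat p_1$ is compatible with $j(s)$ for some $s\in\mathcal A_i$. Each such $j(s)$ forces $j(\dot f)(i)<\kappa$. Hence $p\cat p_1$ forces the range of $j(\dot f)$ to be bounded in $j(\kappa)$. By elementarity, some extension of $p$ forces the range of $\dot f$ to be bounded in $\kappa$.
\end{proof}

\section{The final model}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:prep}, we may assume that $\kappa$ is supercompact and prepared in $\VV$. Let $u$ be given by Lemma \ref{lem:exist}, and let $G$ be $\RR(\omega,u)$-generic over $\VV$. Below, $\alpha'$ and $\alpha''$ are always computed in $\VV$.

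\begin{claim*}
Let $\nu<\kappa$. For densely many $p$, the set attached to the first point $w$ of $p$ with $\kappa_w>\nu$ is empty.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $(w,B)$ be the relevant entry of a given condition. If $w$ has no measures, replace $B$ by $\emptyset$. Otherwise, Definition \ref{def:ms}(b) shows that the first measure of $w$ concentrates on pairs $(v,r)$ with $\emptyset\in F_v$. Choose such a pair in $B$ for which $\kappa_v>\nu$ and the part of the condition preceding $(w,B)$ lies in $\VV_{\kappa_v}$. Then insert $(v,\emptyset)$ and $r$ directly before $(w,B)$.
\end{proof}

Fix an infinite cardinal $\nu<\kappa$ of $\VV[G]$. Choose $p\in G$ and $w$ as in the claim, and set $\beta=\kappa_w$. Since $\emptyset\notin F_u$, we have $\beta<\kappa$. If $w$ is not the first point of $p$, let $v$ be the preceding point, and set $\alpha=\kappa_v\leq\nu$ and $\mu=\alpha''$. If $w$ is the first point, set $\mu=\omega$ and omit everything below that refers to $v$ or $\alpha$. By Proposition \ref{prop:basic}, we have $\VV[G]=\VV[G_0\times G_1\times G_2]$, where $G_0\times G_1\times G_2$ is generic for
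$$\RR(\omega,v)\times\MM(\mu,\beta)\times\RR(\beta'',u).$$

The product of the first two factors has size $\beta$. A subset of $\beta$ in $\VV[G]$ therefore has a name for this product in $\VV[G_2]$ that is coded by a subset of $\beta$. By Lemma \ref{lem:bounded}, this name belongs to $\VV$. Hence
\begin{equation}\label{eq:subsets}
\mathcal P(\beta)^{\VV[G]}\subseteq\VV[G_1][G_0].\tag{$*$}
\end{equation}

By Theorem \ref{thm:block}, the ${<}\mu$-closure of $\MM(\mu,\beta)$ and the fact that $\alpha$ is prepared, the following statements hold in $\VV[G_1]$:
\begin{enumerate}
\item[(A)] $\alpha'$, $\alpha''$ and $\beta$ are weakly inaccessible bases, and the power sets of $\alpha$, $\alpha'$ and $\mu$ have cardinality $\alpha'$, $\alpha''$ and $\beta$, respectively.
\item[(B)] $\wKH(\gamma)$ fails for every regular $\gamma$ in $(\alpha,\alpha')\cup(\alpha',\alpha'')\cup(\mu,\beta)$.
\end{enumerate}
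In $\VV[G_1]$, the partial order $\RR(\omega,v)$ is $\alpha$-centered and has size at most $\alpha'$. It preserves (A) by the $\alpha^+$-chain condition and a count of nice names. It preserves (B) by Theorem \ref{thm:pres}. By \eqref{eq:subsets}, both statements hold in $\VV[G]$.

Work in $\VV[G]$. The cardinal $\nu$ lies in one of the intervals $[\alpha,\alpha')$, $[\alpha',\alpha'')$ and $[\mu,\beta)$. By (A), $2^\nu$ is the right endpoint of this interval. This proves statement (3) of the theorem and shows that $2^\nu\leq\beta<\kappa$. Together with Lemma \ref{lem:regular}, it follows that $\kappa$ is inaccessible.

For statement (2), assume that $\nu$ is uncountable and regular. If $\nu=\nu^{<\nu}$, then ${}^{<\nu}2$ witnesses $\wKH(\nu)$. Conversely, if $\wKH(\nu)$ holds, then (B) implies that $\nu\in\{\alpha,\alpha',\alpha''\}$. In the last two cases, (A) gives $\nu=\nu^{<\nu}$. Suppose that $\nu=\alpha$, and let $\rho<\nu$ be an infinite cardinal. Repeat the above analysis for $\rho$, using a condition in $G$ below $p$. Since $v$ is a point of this condition, we obtain $2^\rho\leq\kappa_v=\nu$. So $\nu=\nu^{<\nu}$ holds in this case too.

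Finally, statement (3) shows that $(\nu^+)^\nu=2^\nu>\nu^+$ for every infinite cardinal $\nu<\kappa$. Hence (1) follows from (2). Since $\kappa$ is inaccessible, all three statements about cardinals below $\kappa$ are absolute to $\VV[G]_\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spaces}]
By Theorem \ref{thm:main}, statements (1) and (3) of the corollary are equivalent and hold at all successor cardinals. If $\gamma=\gamma^{<\gamma}$, then (2) fails by \cite[Theorem 1.5]{LS1}.

Suppose that $\gamma^{<\gamma}>\gamma$, and choose an infinite cardinal $\nu<\gamma$ with $2^\nu>\gamma$. Then $2^\nu=2^\gamma$ by Theorem \ref{thm:main}(3). As observed in \cite{LS2}, this implies (2). Indeed, for every non-empty $C\subseteq{}^\gamma\gamma$ there is a surjection $f:{}^\nu\gamma\to C$, and the map $x\mapsto f(x\res\nu)$ is continuous.
\end{proof}

\section{Open questions}

In our model, weak Kurepa trees survive exactly at the regular cardinals $\gamma$ with $2^{<\gamma}<2^\gamma$. Such cardinals exist in every model of $\ZFC$. The proof of Proposition \ref{prop:arith} shows that they carry weak Kurepa trees unless $2^{<\gamma}\geq\gamma^{+\gamma}$. Removing the remaining trees would therefore require a quite different continuum function.

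\begin{question}
Is it consistent, relative to large cardinals, that $\wKH(\gamma)$ fails for every uncountable regular cardinal $\gamma$?
\end{question}

We did not optimize the large cardinal assumption. Theorem \ref{thm:block} needs only inaccessible cardinals, and supercompactness enters only through Lemmas \ref{lem:prep} and \ref{lem:exist}.

\begin{question}
What is the consistency strength of the failure of the weak Kurepa hypothesis at all successor cardinals? Is a strong cardinal sufficient?
\end{question}

Finally, when Mitchell's forcing collapses a weakly compact cardinal to $\nu^{++}$, it removes both the weak $\nu^+$-Kurepa trees and the $\nu^{++}$-Aronszajn trees. Theorem \ref{thm:main} makes only the first of these conclusions global.

\begin{question}
Is it consistent that, for every infinite cardinal $\nu$, there are neither weak $\nu^+$-Kurepa trees nor $\nu^{++}$-Aronszajn trees?
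\end{question}

\end{document}
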